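\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\fk}{\mathfrak k}
\newcommand{\fc}{\mathfrak c}\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}\newcommand{\n}{\mathfrak n}\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}\newcommand{\CB}{\mathcal B}\newcommand{\CE}{\mathcal E}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}\newcommand{\oU}{\mathrm U}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rank}}\newcommand{\oH}{\operatorname H}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
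\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Archimedean periods of cohomological test vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a reductive subgroup of a real reductive group $G$. We study the integrals over $H$ of matrix coefficients of cohomological representations of $G$. Under a transversality condition of B.~Sun, we evaluate the integral at the cohomological vector as a quotient of volumes. For all Gross--Prasad pairs of codimension one and all tempered cohomological representations, we show that the integral on the minimal $K$-type is a rational multiple of an explicit constant. This proves the Archimedean hypothesis of Prasanna and Venkatesh, and the rationality of the Ichino--Ikeda integrals on minimal $K$-types of discrete series of unitary groups of every signature.
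\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local periods}\label{setup}
Let $\mathbf H\subset\mathbf G$ be connected reductive groups over $\R$, and let $H\subset G$ be the identity components of their groups of real points. Fix a Cartan involution $\theta$ of $\mathbf G$ preserving $\mathbf H$, and put $K:=G^\theta$ and $C:=K\cap H$. Gothic letters denote complexified Lie algebras, and a subscript $0$ denotes their real forms. The Cartan decompositions are
\[
\g=\fk\oplus\p,\qquad \h=\fc\oplus\p_H,\qquad\text{and we put }r:=\dim\p_H .
\]
Write $G_\C,H_\C,K_\C,C_\C$ for the complexifications. Let $U\subset G_\C$ be the compact form with Lie algebra $\fk_0\oplus i\p_0$, and put $U_H:=U\cap H_\C$.

Fix an invariant and $\theta$-invariant symmetric form on $\g_0$, negative on $\fk_0$ and positive on $\p_0$. It gives a $U$-invariant Hermitian norm on $\g$, and all volumes refer to this norm. The Haar measure $dh$ on $H$ is the product of the Riemannian measure on $H/C$ and the probability measure on $C$.

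Let $\q=\fl\oplus\n$ be a $\theta$-stable parabolic subalgebra of $\g$, and let $Q\subset G_\C$ be the corresponding subgroup. Put
\[
L:=Q\cap G,\qquad L_c:=Q\cap K,\qquad U_L:=Q\cap U,\qquad \n_c:=\n\cap\fk .
\]
Let $F$ be an irreducible algebraic representation of $G_\C$, with a $U$-invariant inner product. Assume that $F^{\n}$ is a line on which $L$ acts by a unitary character $\mu$. By Vogan and Zuckerman \cite{VZ}, these data give an irreducible unitary representation $\Pi=A_\q(\mu)$ of $G$ with $\oH^*(\g,K;F^\vee\otimes\Pi)\neq0$, and every irreducible unitary representation with nonzero cohomology arises in this way. Denote by $\tau\subset\Pi$ the bottom layer, which is the minimal $K$-type. The letter $\pi$ is reserved for the number.

Let $\chi$ be an algebraic character of $H_\C$ which is trivial on $C_\C$. For $u\in\tau$, define the local period
\[
P_\chi(u):=\int_H(\Pi(h)u,u)\,\chi(h)\,dh ,
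\]
and write $P(u)$ when $\chi=1$.

For Gross--Prasad pairs, $P(u)$ is the Archimedean factor in the Ichino--Ikeda formula \cite{II,Ha}. Its value is needed whenever that formula is compared with a rational structure on cohomology, and two lines of work have had to make an assumption about it. Prasanna and Venkatesh \cite{PV} test their conjecture on the action of motivic cohomology against the Ichino--Ikeda formula. They take as a working hypothesis that the period of the cohomological vector equals, up to an algebraic factor, the quotient of L-factors that occurs at unramified places. Grobner, Harris and Lin \cite{GHL} need an analogous rationality property for discrete series of unitary groups. The purpose of this paper is to prove both statements (Theorems \ref{app1} and \ref{app2}).

\subsection{Transversal pairs}
Sun \cite{Su1} discovered that the conditions $\q+\h=\g$ and $\q\cap\h=\bar\q\cap\h$ make the degrees match in a restriction map of Zuckerman cohomology. He used this to construct invariant functionals and to show that they do not vanish on $\tau$. We use the same matching of dimensions as a change of variables, and it computes the period.

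Assume that
\begin{equation}\label{trans}
\q+\h=\g\qquad\text{and}\qquad \q\cap\h=\bar\q\cap\h\subset\fk .
\end{equation}
Then $r=\dim(\n\cap\p)$, and by \cite{VZ} the space
\[
\oH^r(\g,K;F^\vee\otimes\Pi)=\Hom_K(\wedge^r\p\otimes F,\Pi)
\]
is one-dimensional. We give it the Hilbert--Schmidt norm. Let $\nu\in\wedge^r\p_H$ be a unit vector.

\begin{thm}\label{main1}
Assume \eqref{trans}. Let $e\in F$ satisfy $he=\chi(h)e$ for all $h\in H_\C$. Let $\omega\in\oH^r(\g,K;F^\vee\otimes\Pi)$, and put $u:=\omega(\nu\otimes e)$. Then $P_\chi(u)$ converges absolutely, and
\[
P_\chi(u)=m\cdot\frac{\vol(U/U_L)}{\vol(K/L_c)\,\vol(U_H/C)}\cdot\frac{\|\omega\|^2\,\|e\|^2}{\dim F},
\]
where $m$ is the index of $C_\C\cap Q$ in $H_\C\cap Q$, which is finite.
\end{thm}

The vector $u$ is the one at which the modular symbol at infinity is evaluated. The representation $\Pi$ need not be tempered here.

\begin{example}
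Let $G=\mathrm{SL}_2(\R)$, with $G/K$ of curvature $-1$, and let $H$ be the positive diagonal subgroup. Let $\Pi$ be the discrete series of even lowest weight $k$, so that $\dim F=k-1$. Here $m=2$ and $\vol(U/U_L)=\vol(U_H/C)=4\pi$. For $\omega$ and $e$ of norm one, the theorem gives $P(u)=2/(k-1)$. This agrees with the direct computation
\[
P(u)=\frac12\cdot\frac{\Gamma(\frac{k-1}2)}{\sqrt\pi\,\Gamma(\frac k2)}\cdot\int_\R\cosh^{-k}(s/2)\,ds .
\]
\end{example}

\subsection{Gross--Prasad pairs}\label{gp}
Now let $G=G_1\times H$, with $H$ embedded diagonally, where $(G_1,H)$ is the pair of identity components of one of
\begin{gather}
(\GL_{n+1}(\R),\GL_n(\R)),\quad(\GL_{n+1}(\C),\GL_n(\C)),\quad(\SO_{n+1}(\C),\SO_n(\C)),\label{list1}\\
(\oU(a+1,b),\oU(a,b)),\quad(\SO(a+1,b),\SO(a,b)).\label{list2}
\end{gather}
We use the standard matrix realizations, the inverse conjugate transpose as $\theta$, and the form $\operatorname{Re}\operatorname{tr}(XY)$ on each factor. The tempered cohomological representations are the $A_\q(\mu)$ with $\q$ a Borel subalgebra.

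For the pairs \eqref{list2}, condition \eqref{trans} usually fails. Its analogue for the compact pair $(K,C)$ survives, and this is enough for the following result.

\begin{thm}\label{main2}
Let $(G,H)$ be one of the above pairs, and let $\Pi$ be any tempered cohomological representation of $G$. Then $\dim\tau^C\le1$, and every nonzero $u\in\tau^C$ satisfies
\[
\frac{P(u)}{(u,u)}\in\Q_{>0}\cdot\frac{\pi^r}{\vol(U_H/C)} .
\]
\end{thm}

Since $P(u)$ depends only on the $C$-average of $u$, this describes $P$ on all of $\tau$.

\begin{remarks}
(a) For general linear groups, the non-vanishing of the modular symbol at infinity is due to Sun \cite{Su2}. He uses the positivity of matrix coefficients, which is also our starting point. Li, Liu and Sun \cite{LLS} determine how the modular symbol varies with $F$, relative to its value for trivial coefficients. For $\GL_{n+1}(\C)\times\GL_n(\C)$, Ishii and Miyazaki \cite{IM} compute Rankin--Selberg integrals on minimal $K$-types in the Whittaker model. We know of no earlier evaluation, for general $n$, in the real linear case or the complex orthogonal case.

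(b) For discrete series, non-vanishing results on minimal $K$-types go back to Harris and Li \cite{HL}. The Archimedean constant for $\oU(n-1,1)\supset\oU(n-2,1)$ is the subject of recent work of Januszewski \cite{Ja}. Theorem \ref{main2} has no restriction on the signature.

(c) We do not treat higher $K$-types, or Bessel models of larger codimension.
\end{remarks}

Section \ref{unf} converts $P_\chi(u)$ into a positive integral over a homogeneous space of $H_\C$. Under \eqref{trans}, this space covers the open orbit in $G_\C/Q$, and Schur orthogonality finishes the computation (Section \ref{pf1}). For Gross--Prasad pairs it is an orbit of possibly smaller dimension, and we integrate along a tower of projective lines (Section \ref{pf2}). The two applications are in Sections \ref{first} and \ref{second}.

\section{Unfolding the local period}\label{unf}

\subsection{Norms and measures}
Let $g\mapsto g^*$ be the antiholomorphic anti-involution of $G_\C$ which is inversion on $U$. For a character $\eta$ of $Q$, put
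\[
|g|_\eta:=|\eta(q)|\qquad(g=xq,\ x\in U,\ q\in Q).
\]
If a unit vector $w$ of an algebraic representation transforms under $Q$ by $\eta$, then $|g|_\eta=\|gw\|$. We use the same notation for $K_\C$ and its parabolic subgroup $Q_c:=Q\cap K_\C$. The two notations agree on $K_\C$, because $K_\C=KQ_c$.

Characters are written additively. Let $2\rho$ and $2\rho_c$ be the characters of $Q$ and $Q_c$ on the top exterior powers of $\n$ and $\n_c$. Put $\xi:=\mu+2\rho$. The space $\tau^{\n_c}$ is spanned by a unit vector $v$, of weight
\begin{equation}\label{mutau}
\mu_\tau=\xi|_{Q_c}-2\rho_c .
\end{equation}

Every subquotient of $\g$ inherits a Hermitian norm, and so a Lebesgue measure. We use these to normalize invariant measures on complex homogeneous spaces. In particular, $\CB:=G_\C/Q$ and $\CB_c:=K_\C/Q_c$ carry measures invariant under $U$ and $K$. Since $\|X-X^*\|^2=2\|X\|^2$ for $X\in\bar\n$, their total masses are
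\begin{equation}\label{mass}
|\CB|=2^{-\dim\n}\vol(U/U_L),\qquad|\CB_c|=2^{-\dim\n_c}\vol(K/L_c).
\end{equation}
Translation by $g\in G_\C$ has Jacobian $|g|_{2\rho}^{-2}$ at the base point of $\CB$. The same holds for $\CB_c$, with $2\rho_c$ in place of $2\rho$.

We also recall \cite{Ma} that for a compact connected group $M$ with maximal torus $T$,
\begin{equation}\label{volume}
\vol(M/T)=\prod_{\alpha>0}\frac{2\pi}{\langle\rho_M,\alpha\rangle}.
\end{equation}

\subsection{Matrix coefficients of the bottom layer}
The next formula is due to Flensted-Jensen \cite{FJ} for discrete series, and to Sun \cite{Su3} in general. We recall how it comes out of the construction of \cite{Su1}.

\begin{lem}\label{coef}
For $u\in\tau$ and $Y\in\p_0$,
\[
(\Pi(\exp Y)u,u)=\dim\tau\int_K|(u,kv)|^2\,|\exp(Y/2)k|_\xi^{-2}\,dk,
\]
where $dk$ has mass one.
\end{lem}

\begin{proof}
Put $V:=\oU(\g)\otimes_{\oU(\bar\q)}\C_\xi$. The $(\g,K)$-module of $\Pi$ is $\oH^{\dim\n_c}(\fk,L_c;\C[K]\otimes V)$, where $X\in\g$ acts by $(Xf)(k)=(\Ad_kX)f(k)$. The vector $u$ is represented by the cocycle which factors through the line $\wedge^{\mathrm{top}}(\fk/(\bar\q\cap\fk))$ and has value $f_u(k)=(ku,v)\cdot1$. See \cite[Sections 2.1 and 3.1]{Su1}.

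Sun's construction for the diagonal in $G\times G$ gives an invariant Hermitian form on this module. One takes the cup product of two cocycles, applies the invariant Hermitian form of $V$ with $\langle1,1\rangle=1$, and integrates over $K$. As $\Pi$ is irreducible, this form is a multiple of the inner product, and Schur orthogonality fixes the multiple. Hence
\[
(Zu,u)=\dim\tau\int_K|(ku,v)|^2\,\langle(\Ad_kZ)1,1\rangle\,dk\qquad(Z\in\oU(\g)).
\]

For small $Y$, write $\exp Y=nl\bar n$ with $n\in\exp\n$, $\bar n\in\exp\bar\n$ and $l$ in the Levi factor. The series $\sum_j\langle Y^j1,1\rangle/j!$ is the Taylor series of $\xi(l)$. If $w$ is a unit vector of $Q$-weight $\xi$, then
\[
\xi(l)^{-1}=(\exp(-Y)w,w)=|\exp(-Y/2)|_\xi^2=|\exp(Y/2)|_\xi^2 .
\]
The last equality holds because $\theta$ preserves $U$, $Q$ and $\xi$. Replacing $k$ by $k^{-1}$, we see that the two sides of the lemma have the same Taylor series at $Y=0$. Both are real analytic on $\p_0$.
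\end{proof}

\subsection{The unfolding}
For $Y\in\p_{H,0}$, put $J(Y):=\det\big(\frac{\sinh\ad Y}{\ad Y}\big|_{\p_H}\big)$. The Riemannian measure on $H/C$ is $J(Y)\,dY$.

\begin{lem}\label{mostow}
Let $S$ be a reductive algebraic subgroup of $C_\C$. Let $f\ge0$ be a measurable function on $H_\C$ which is left $U_H$-invariant and right $S$-invariant. Then
\[
\int_{C_\C/S}\int_{\p_{H,0}}f(\exp(Y/2)c)\,J(Y)\,dY\,dc=\frac{2^r}{\vol(U_H/C)}\int_{H_\C/S}f(h)\,dh .
\]
\end{lem}

\begin{proof}
The space $C\backslash C_\C$ is totally geodesic in the symmetric space $U_H\backslash H_\C$. Its tangent space is $i\fc_0$ and its normal space is $\p_{H,0}$. The normal exponential map is a diffeomorphism \cite{Mo}, and its Jacobian at $Z\in\p_{H,0}$ is
\[
\det(\cosh\ad Z|_{\fc})\cdot\det\Big(\frac{\sinh\ad Z}{\ad Z}\Big|_{\p_H}\Big).
\]
The operator $(\ad Z)^2$ has the same nonzero eigenvalues on $\fc$ as on $\p_H$, with multiplicities. Since $\cosh t\sinh t/t=\sinh(2t)/(2t)$, the Jacobian equals $J(2Z)$. Substituting $Y=2Z$ proves the lemma for trivial $S$.

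In general, apply this case to $f\beta$. Here $\beta\geq 0$ is a left $U_H$-invariant function with $\int_S\beta(hs)\,ds=1$ for all $h$.
\end{proof}

\begin{prp}\label{unfold}
Assume that $\fc+(\q\cap\fk)=\fk$ and that $S_c:=C_\C\cap Q$ is reductive. Let $j_c$ be the modulus of the determinant of the isomorphism $\fc/\fs_c\to\fk/(\q\cap\fk)$. If $u\in\tau^C$ is nonzero, then $(u,v)\ne0$, $|\xi|=1$ on $S_c$, and
\[
P_\chi(u)=\frac{2^r\,j_c^2\,\dim\tau\,|(u,v)|^2}{|\CB_c|\,\vol(U_H/C)}\int_{H_\C/S_c}|\chi(h)|^2\,|h|_\xi^{-2}\,dh .
\]
Both sides are integrals of positive functions, possibly infinite.
\end{prp}

\begin{proof}
The orbit $C_\C/S_c$ is open in $\CB_c$, so the vectors $cv$ with $c\in C_\C$ span $\tau$. Also $(u,cv)=(c^*u,v)=(u,v)$. Hence $(u,v)\neq0$, and $\mu_\tau$ is trivial on $S_c$. Since $S_c$ and $C_\C$ are unimodular, $|2\rho_c|=1$ on $S_c$. By \eqref{mutau}, $|\xi|=1$ on $S_c$.

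As $u$ is fixed by $C$, we have
\[
P_\chi(u)=\int_{\p_{H,0}}(\Pi(\exp Y)u,u)\,\chi(\exp Y)\,J(Y)\,dY .
\]
Insert Lemma \ref{coef}. The integrand there is a function on $K/L_c=\CB_c$. At the point $cQ_c$, with $c\in C_\C$, its value is
\[
|(u,v)|^2\;|c|_{\mu_\tau}^{-2}\;|c|_\xi^{2}\;|\exp(Y/2)c|_\xi^{-2}.
\]
The probability measure of $\CB_c$ pulls back to $|\CB_c|^{-1}j_c^2\,|c|_{2\rho_c}^{-2}\,dc$ on $C_\C/S_c$. By \eqref{mutau}, the three powers of $|c|$ cancel. Finally $\chi(\exp Y)=|\chi(\exp(Y/2)c)|^2$. Now apply Tonelli's theorem and Lemma \ref{mostow}.
\end{proof}

\section{A proof of Theorem \ref{main1}}\label{pf1}

We may assume that $\omega$ and $e$ are nonzero. Put $S:=H_\C\cap Q$. By \eqref{trans}, the groups $S$ and $S_c$ have the same Lie algebra $\fs=\fl\cap\h$. This algebra is stable under $*$, so both groups are reductive, and $m=[S:S_c]$ is finite. Taking $\theta$-fixed parts in \eqref{trans} shows that Proposition \ref{unfold} applies.

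The isomorphism $\h/\fs\to\g/\q$ commutes with $\theta$. So the modulus of its determinant is $j_cj_p$, where $j_p$ is that of $\p_H\to\p/(\q\cap\p)$. Let $w\in F^\n$ and $w'\in\wedge^r(\n\cap\p)$ be unit vectors.

\begin{lem}\label{vector}
The vector $u$ lies in $\tau^C$, and
\[
\dim\tau\,|(u,v)|^2=j_p^2\,|(e,w)|^2\,\|\omega\|^2 .
\]
\end{lem}

\begin{proof}
The vector $w'\otimes w$ transforms under $Q_c$ by $\mu_\tau$. It therefore generates a copy of $\tau$ in $\wedge^r\p\otimes F$. Project orthogonally to this copy, and identify it with $\tau\subset\Pi$ by sending $w'\otimes w$ to $v$. This gives a $K$-equivariant map whose norm squared is $\dim\tau$, and $\omega$ is a multiple of it. Hence $u\in\tau$ and
\[
\dim\tau\,|(u,v)|^2=\|\omega\|^2\,|(\nu,w')|^2\,|(e,w)|^2 .
\]
The number $j_p$ is the modulus of the determinant of the orthogonal projection $\p_H\to\bar\n\cap\p$. Complex conjugation preserves $\p_H$ and exchanges $\n\cap\p$ with $\bar\n\cap\p$, so $|(\nu,w')|=j_p$. The connected group $C$ fixes both $\nu$ and $e$, so it fixes $u$.
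\end{proof}

\begin{lem}\label{schur}
One has
\[
j_c^2\,j_p^2\,|(e,w)|^2\int_{H_\C/S}|\chi(h)|^2\,|h|_\xi^{-2}\,dh=|\CB|\,\frac{\|e\|^2}{\dim F}.
\]
\end{lem}

\begin{proof}
By Schur orthogonality for $U$, the right side is the integral over $\CB$ of the function
\[
gQ\mapsto|(e,gw)|^2\,|g|_\mu^{-2}.
\]
The orbit $H_\C/S$ is open in $\CB$, and the measure of $\CB$ pulls back to $j_c^2j_p^2\,|h|_{2\rho}^{-2}\,dh$. For $h\in H_\C$ we have $|(e,hw)|=|(h^*e,w)|=|\chi(h)|\,|(e,w)|$. Since $\xi=\mu+2\rho$, the lemma follows.
\end{proof}

In particular $(e,w)\neq0$, so $u\neq0$. The integral over $H_\C/S_c$ is $m$ times the integral over $H_\C/S$. Proposition \ref{unfold} and the two lemmas give
\[
P_\chi(u)=m\cdot\frac{2^r\,|\CB|}{|\CB_c|\,\vol(U_H/C)}\cdot\frac{\|\omega\|^2\|e\|^2}{\dim F}.
\]
As $\dim\n-\dim\n_c=r$, formula \eqref{mass} completes the proof. \qed

\section{A proof of Theorem \ref{main2}}\label{pf2}

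Let $(G,H)$ be as in Section \ref{gp}, and let $Q=B$ be a Borel subgroup. Put $E:=\Q(i)$. The matrix realizations define $G_\C,H_\C,K_\C,C_\C$ and $\theta$ over $E$. These groups are split over $E$, and $*$ preserves $E$-points. In this section ``rational'' means defined over $E$, and a Hermitian form is rational if its values on rational vectors lie in $E$.

\subsection{Orbits on the flag variety}
The pair $(G_\C,H_\C)$ is a product of one or two copies of
\[
(\GL(W')\times\GL(W),\GL(W))\qquad\text{or}\qquad(\SO(W')\times\SO(W),\SO(W)),
\]
where $W'=W\oplus\C z$. In the next two proofs it suffices to treat one copy. A point of $\CB$ is then a pair $(B_1,B_2)$ of Borel subgroups of the larger and the smaller group. Its stabilizer in $H_\C$ is $B_1\cap B_2$.

\begin{lem}\label{conn}
The stabilizer in $H_\C$ of any point of $\CB$ is connected.
\end{lem}

\begin{proof}
Unipotent elements lie in the identity component, so let $s\in B_1\cap B_2$ be semisimple. The eigenspaces of $s$ on $W'$ with eigenvalue different from $1$ lie in $W$. Let $M$ be the identity component of the group of elements of $H_\C$ which commute with $s$ and act trivially on the $1$-eigenspace. It is a product of general linear groups and, in the orthogonal case, of the special orthogonal group of the $(-1)$-eigenspace. The element $s$ lies in the center of $M$.

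The group $M$ is a direct factor of the connected centralizer of $s$, both in the larger group and in the smaller one. So $B_1\cap M$ and $B_2\cap M$ are Borel subgroups of $M$. They have a maximal torus in common, and this torus contains $s$.
\end{proof}

For a simple root $\alpha$, let $p_\alpha:\CB\to\CB_\alpha$ be the corresponding $\mathbb P^1$-fibration. The next lemma is essentially a result of Colarusso and Evens \cite{CE}. We give a short proof which keeps track of rationality.

\begin{lem}\label{lower}
Let $O$ be the $H_\C$-orbit of a rational point of $\CB$, and assume that $O$ is not closed. Then there are a simple root $\alpha$ and an orbit $O'$ of a rational point such that $\dim O'=\dim O-1$ and $O$ is dense in $p_\alpha^{-1}p_\alpha(O')$.
\end{lem}

\begin{proof}
Let $\fb=\fb_1\oplus\fb_2$ be the Borel subalgebra at the given point, and let $\fb^\alpha\supset\fb$ be the minimal parabolic subalgebra of type $\alpha$. We claim that $\fb^\alpha\subset\h+\fb$ for some $\alpha$.

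Suppose not. The space $(\h+\fb)^\perp$ is the intersection of $\h^\perp$ with the nilradical of $\fb$. For each $\alpha$, it contains an element whose $\alpha$-component is nonzero. Hence it contains a regular nilpotent element $(X,-A)$. Orthogonality to $\h$ means that
\[
X=\begin{pmatrix}A&y\\ y'&d\end{pmatrix}\qquad\text{on }W\oplus\C z .
\]
We have $\det(t-X)=\det(t-A)\,(t-d-y'(t-A)^{-1}y)$. As $X$ and $A$ are nilpotent, $d=0$ and $y'A^ky=0$ for all $k\ge0$. Put $W_0:=\C[A]y$.

In the linear case, choose an $A$-stable full flag of $W$ passing through $W_0$. Form a flag of $W'$ by inserting the vector $z$ immediately after $W_0$. This flag is $X$-stable, because $y'$ vanishes on $W_0$.

In the orthogonal case, $y'=-\langle y,\cdot\,\rangle$, so $W_0$ is isotropic. Choose an $A$-stable maximal isotropic flag of $W$ passing through $W_0$. Its members are orthogonal to $y$, so they are $X$-stable.

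In both cases we obtain Borel subalgebras $\fb_2'\subset\fb_1'$ containing $A$ and $X$ respectively. A regular nilpotent element lies in only one Borel subalgebra. Hence $\fb_2=\fb_2'\subset\fb_1'=\fb_1$, and $O$ is closed. This contradiction proves the claim.

For such an $\alpha$, let $\Sigma\subset H_\C$ be the stabilizer of the fiber of $p_\alpha$ through the given point. The $\Sigma$-orbit of that point is open in the fiber. The group $\Sigma$ is contained in $B_1$ or in $B_2$, so its identity component is solvable and split over $E$. It therefore fixes a rational point of the fiber. Let $O'$ be the orbit of that point.
\end{proof}

\subsection{Inner products of holomorphic forms}
Let $\CE$ be a $G_\C$-equivariant vector bundle on $\CB$, defined over $E$, with a $U$-invariant metric which is rational at one rational point. We call such an $\CE$ admissible. The metric is then rational at every rational point. Indeed, if $B$ and $g$ are rational, then $g^*g=n^*tn$ with rational $n\in B$ unipotent and $t\in B\cap B^*$. In the frame given by $g$, the metric at $gB$ is $(tn\,\cdot\,,n\,\cdot\,)$.

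Let $Z$ be a smooth variety mapping to $\CB$, with canonical bundle $\Omega_Z$. Two sections of $\Omega_Z\otimes\CE$ pair to a measure on $Z$. No metric on $Z$ is involved, and we normalize so that $|dx_1\wedge\dots\wedge dx_d|^2$ is Lebesgue measure. Integration gives the $L^2$ inner product.

\begin{lem}\label{homog}
Let $M\subset G_\C$ be a connected reductive rational subgroup which is stable under $*$. Let $Z\subset\CB$ be a closed $M$-orbit with a rational point. If $\CE$ is admissible, the $L^2$ inner product on $\oH^0(Z,\Omega_Z\otimes\CE)$ is $\pi^{\dim Z}$ times a rational Hermitian form.
\end{lem}

\begin{proof}
The group $M\cap U$ acts transitively on $Z$. Give $Z$ the invariant metric induced by the norm on $\mathfrak m$. By \eqref{mass} and \eqref{volume} for $M$, its volume lies in $\pi^{\dim Z}\Q$.

Evaluation at the rational point defines a rational Hermitian form on the space of sections. The $L^2$ inner product is the volume of $Z$ times the average of this form over $M\cap U$. Averaging is the projection to the invariants of the Lie algebra of $M\cap U$. This Lie algebra has a basis of rational elements, so the projection is rational.
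\end{proof}

\begin{prp}\label{tower}
Let $O$ be the $H_\C$-orbit of a rational point of $\CB$, and let $\CE$ be admissible. Let $s$ be a regular section of $\Omega_O\otimes\CE$, defined over $E$ and square integrable. Then $\|s\|^2_{L^2}\in\pi^{\dim O}\Q$.
\end{prp}

\begin{proof}
We use a tower of Bott--Samelson type, as in \cite{RS}. Repeated use of Lemma \ref{lower} gives a closed orbit $Z_0$ with a rational point, and smooth projective varieties
\[
Z_k:=Z_{k-1}\times_{\CB_{\alpha_k}}\CB\qquad(1\le k\le l)
\]
defined over $E$. Each $Z_k$ maps to $\CB$ by the second projection. The map $Z_l\to\overline O$ is surjective and generically finite.

We show by induction on $k$ that the conclusion of Lemma \ref{homog} holds for $Z_k$ and all admissible $\CE$. For $k=0$ it is that lemma. For $k>0$, let $\CE'$ be the equivariant bundle on $\CB$ whose fiber at $x$ is
\[
\oH^0(\mathbb P_x,\Omega_{\mathbb P_x}\otimes\CE),\qquad\mathbb P_x:=p_{\alpha_k}^{-1}p_{\alpha_k}(x).
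\]
Give this fiber $\pi^{-1}$ times its $L^2$ inner product. By Lemma \ref{homog} for the Levi subgroup of type $\alpha_k$, the bundle $\CE'$ is admissible. We have
\[
\oH^0(Z_k,\Omega_{Z_k}\otimes\CE)=\oH^0(Z_{k-1},\Omega_{Z_{k-1}}\otimes\CE')
\]
over $E$. By Fubini's theorem, the inner product on the left is $\pi$ times that on the right. This completes the induction.

Pull $s$ back to a meromorphic section on $Z_l$. Its norm squared is multiplied by the degree of $Z_l\to\overline O$, so it remains finite. A form with a pole along a divisor is not square integrable. Hence the pullback is regular, and the statement just proved applies to it.
\end{proof}

\subsection{Completion of the proof}
The compact pair $(K,C)$ is the product of a pair $(K'\times C',C')$ and a pair $(K''\times K'',K'')$. Here $(K',C')$ is $(\oU(l+1),\oU(l))$ or $(\SO(l+1),\SO(l))$ for some $l$. The group $K''$ is $\oU(b)$ or $\SO(b)$ in the cases \eqref{list2}, and is trivial in the cases \eqref{list1}.

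The first pair is spherical. Its generic stabilizer on the flag variety is trivial, by a dimension count and Lemma \ref{conn}. For the second pair, the generic stabilizer is a maximal torus. So $C_\C$ has an open orbit on $\CB_c$, and the stabilizer is a torus.

Replacing $\q$ by a $K$-conjugate changes neither $\Pi$ nor $\tau$. Rational points are dense in $\CB_c$, so we may assume that the base point is a rational point of the open orbit. Then $B$ is rational, since it is defined by a cocharacter of a split maximal torus of $Q_c$.

Proposition \ref{unfold} now applies. It shows that $u\mapsto(u,v)$ is injective on $\tau^C$, so $\dim\tau^C\le1$. Let $u\in\tau^C$ be nonzero. Since $\Pi$ is tempered, $P(u)$ converges; see \cite{II,Ha} and \cite[Section 6]{SV}. Hence
\[
I:=\int_{H_\C/S_c}|h|_\xi^{-2}\,dh<\infty .
\]

We claim that $S:=H_\C\cap B$ equals $S_c$. By Lemma \ref{conn}, $S=N'\rtimes T'$, with $N'$ unipotent and $T'$ a torus containing $S_c$. Integrate first along the fibers of $H_\C/S_c\to H_\C/S$. Each fiber is $N'\times(T'/S_c)$, and the measure on it is Haar measure times a positive character of $T'/S_c$. Its mass is infinite unless both factors are trivial. This proves the claim.

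Thus $I$ is an integral over the orbit $O=H_\C/S$, whose dimension is $\dim\n_c+r$. The torus $S$ acts trivially on $\wedge^{\mathrm{top}}(\h/\fs)$. Also $\xi$ is trivial on $S$, because $|\xi|=1$ there. Let $\CE$ be the line bundle $G_\C\times_B\C_{-\xi}$. Then $\Omega_O\otimes\CE$ has a nonzero rational $H_\C$-invariant section. Its pointwise norm squared is $|h|_\xi^{-2}\,dh$, up to a factor in $\Q_{>0}$. Proposition \ref{tower} gives
\[
I\in\pi^{\dim\n_c+r}\,\Q_{>0}.
\]

The representation $\tau$, its inner product up to a scalar, and the lines $\tau^C$ and $\C v$ are all rational. So $|(u,v)|^2/(u,u)$ lies in $E\cap\R=\Q$, and so does $j_c^2$. Finally $|\CB_c|\in\pi^{\dim\n_c}\Q$, by \eqref{mass} and \eqref{volume}. Inserting all this in Proposition \ref{unfold} proves the theorem. \qed

\section{The first application}\label{first}

\subsection{The hypothesis of Prasanna and Venkatesh}
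Let $(G,H)$ come from the list \eqref{list1}, and let $k=\R$ or $\C$ be the field of definition. Let $\Pi=\Pi_1\otimes\Pi_2$ be an irreducible tempered representation of $\mathbf G(\R)$ with $\oH^*(\g,K;F^\vee\otimes\Pi)\ne0$.

In the linear cases, let $\chi$ be the character whose restriction to $H$ is $|\det|_k^{\,j}$, where $j\in\mathbb Z$. In the orthogonal case, let $\chi=1$. Assume that $F$ has a nonzero $\chi$-eigenvector $e$. This is the usual condition under which the modular symbol is defined.

Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. Let $\Delta:=\prod_i\Gamma_k(d_i)$, where the $d_i$ are the degrees of the basic invariants of $\GL_{n+1}$ or $\SO_{n+1}$. Define
\[
\mathcal L:=\frac{\Delta}{L(1,\Pi,\Ad)}\cdot
\begin{cases}
L(\frac12+j,\Pi_1\times\Pi_2)\,L(\frac12-j,\Pi_1^\vee\times\Pi_2^\vee)&\text{(linear cases)},\\
L(\frac12,\Pi_1\times\Pi_2)&\text{(orthogonal case)}.
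\end{cases}
\]
For $j=0$, the same expression at an unramified place is the local period of the spherical vector, when a maximal compact subgroup has mass one.

\begin{thm}\label{app1}
Let $\omega\in\oH^r(\g,K;F^\vee\otimes\Pi)$ be nonzero, and put $u:=\omega(\nu\otimes e)$. Then
\[
\frac{P_\chi(u)}{\|\omega\|^2\|e\|^2}=\frac1{\dim F}\cdot\frac{\vol(U/U_L)}{\vol(K/L_c)\,\vol(U_H/C)},
\]
where $U_L$ and $L_c$ are maximal tori of $U$ and $K$. This number is $\mathcal L$ times the square root of a positive rational number. If $\chi=1$, the same is true of $P(u)/(u,u)$.
\end{thm}

For trivial $F$, this is the Archimedean working hypothesis of \cite{PV}, stated in the normalizations of this paper. The theorem allows every coefficient system for which the modular symbol is defined. It shows in particular that the modular symbol at infinity for $\SO_{n+1}(\C)\times\SO_n(\C)$ is nonzero.

For $k=\R$, the group $H$ has index two in $\mathbf H(\R)$. If $u$ is fixed by $\mathrm O(n)$, then $P_\chi(u)$ equals the integral over $\mathbf H(\R)$, provided $\mathrm O(n)$ is given mass one.

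\subsection{A proof of Theorem \ref{app1}}
There is a $\theta$-stable Borel subalgebra $\q$ with $\q\oplus\h=\g$. For $k=\R$, see \cite[Section 2.2]{Su2}. For $k=\C$, the $\theta$-stable Borel subalgebras correspond to the points of the flag variety of the complex group $G$, and any point of the open $H$-orbit will do. So \eqref{trans} holds, and $m=1$ by Lemma \ref{conn}.

If $k=\C$, then $\Pi=A_\q(\mu)$. If $k=\R$, then $\Pi|_G$ is the orthogonal sum of $A_\q(\mu)$ and its conjugate under an element of $\mathrm O(n)\subset\mathbf H(\R)$ of determinant $-1$. Theorem \ref{main1} applies to each summand with the same constant, and both $P_\chi(u)$ and $\|\omega\|^2$ are additive. This proves the displayed formula.

Put
\[
\delta:=\tfrac12(r-\rk\h+\rk\fc).
\]
By \eqref{volume}, the quotient $\vol(U/U_L)/\vol(K/L_c)$ lies in $\pi^r\Q$, and $\vol(U_H/C)^2$ lies in $\pi^{2(r-\delta)}\Q$. So the square of the displayed number lies in $\pi^{2\delta}\Q$. By Theorem \ref{main2}, the same holds for $P(u)/(u,u)$ when $\chi=1$. It remains to prove the following lemma.

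\begin{lem}
One has $\mathcal L\in\pi^\delta\,\Q_{>0}$.
\end{lem}

\begin{proof}
The Langlands parameter of $\Pi$ restricts to $z\mapsto(z/\bar z)^\lambda$ on $\C^\times$, where $\lambda$ is the infinitesimal character of $F$. For $k=\C$ we mean its first component. Let $\mathcal A$ be the set of roots of the dual group. Let $\mathcal R$ be the multiset of weights of the representation which defines the numerator of $\mathcal L$. Then $\alpha(\lambda)\in\mathbb Z\setminus\{0\}$ for $\alpha\in\mathcal A$, and $\varpi(\lambda)\in\frac12+\mathbb Z$ for $\varpi\in\mathcal R$.

Since $F\circ\theta\cong F$, the representation $F$ has eigenvectors for both $\chi$ and $\chi^{-1}$. By the classical branching laws, the infinitesimal characters of $\Pi_1$ and $\Pi_2^\vee$ interlace, and $|\varpi(\lambda)|\ge|j|+\frac12$ for all $\varpi$. Here $j=0$ in the orthogonal case. So every $\Gamma_\C$ below is evaluated at a positive integer. Interlacing also gives
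\begin{equation}\label{cancel}
\sum_{\varpi\in\mathcal R}|\varpi(\lambda)|=\sum_{\alpha\in\mathcal A}|\alpha(\lambda)|,
\end{equation}
as one sees by comparing the coefficients of each coordinate of $\lambda$. Note that $\Gamma_\C(l)\in\pi^{-l}\Q$ and $\Gamma_\R(l)\in\pi^{-\lfloor l/2\rfloor}\Q$ for positive integers $l$.

Let $k=\C$. Each $\varpi\in\mathcal R$ contributes $\Gamma_\C(\frac12\pm j+|\varpi(\lambda)|)$, and the two signs occur equally often. The adjoint L-factor is
\[
\Gamma_\C(1)^{\rk_\C G}\prod_{\alpha\in\mathcal A}\Gamma_\C(1+|\alpha(\lambda)|).
\]
By \eqref{cancel}, the exponent of $\pi$ in $\mathcal L$ is $\dim_\C G-\frac12|\mathcal R|-\sum_id_i$. The following table shows that this equals $\delta$.
\[
\begin{array}{c|c|c|c|c}
H&\dim_\C G&\frac12|\mathcal R|&\sum d_i&\delta\\ \hline
\GL_n(\C)&n^2+(n+1)^2&n(n+1)&\frac12(n+1)(n+2)&\frac12n(n-1)\\
\SO_{2l}(\C)&4l^2&2l^2&l(l+1)&l(l-1)\\
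\SO_{2l+1}(\C)&(2l+1)^2&2l(l+1)&(l+1)^2&l^2
\end{array}
\]

Let $k=\R$, and put $b_l:=\lfloor l^2/4\rfloor$. Then $\delta=b_n$ and $b_n+b_{n+1}=\frac12n(n+1)$. Now each pair of opposite nonzero weights contributes one factor $\Gamma_\C$. In addition, the zero weights of the adjoint representation of $\GL_l$ contribute $\Gamma_\R(1)^{\lceil l/2\rceil}\Gamma_\R(2)^{\lfloor l/2\rfloor}$.

After the cancellation \eqref{cancel}, the exponents of $\pi$ are as follows. The Rankin--Selberg factors give $-(b_n+b_{n+1})$, and $\Delta$ gives $-b_{n+1}$. The inverse of the adjoint factor of $\GL_l$ gives $\lfloor l/2\rfloor+\frac12l(l-1)=2b_l$, for $l=n$ and $l=n+1$. The sum is $b_n$.
\end{proof}

\section{The second application}\label{second}

Let $G=\oU(a+1,b)\times\oU(a,b)$ and $H=\oU(a,b)$. Every discrete series representation of $G$ is an $A_\q(\mu)$ with $\q$ a Borel subalgebra. Put
\[
d^\natural h:=\vol(U_H/C)^{-1}\,dh .
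\]
This is the Haar measure for which the formal degree of a discrete series of $H$ is the dimension of the finite-dimensional representation with the same infinitesimal character. For $u\in\tau$, write $u^C$ for its average over $C$.

\begin{thm}\label{app2}
For every discrete series representation $\Pi$ of $G$, there is a positive rational number $\varrho$ such that
\[
\int_H(\Pi(h)u,u')\,d^\natural h=\varrho\cdot(u^C,u'^C)\qquad\text{for all }u,u'\in\tau .
\]
\end{thm}

\begin{proof}
The left side is unchanged when $u$ and $u'$ are replaced by their $C$-averages. By Theorem \ref{main2}, $\dim\tau^C\le1$, so the formula holds with some
\[
\varrho\in\Q_{>0}\cdot\pi^r\vol(U_H/C)^{-2}.
\]
Here $r=2ab$. The groups $U_H$ and $C$ have a common maximal torus, so \eqref{volume} gives $\vol(U_H/C)\in\pi^{ab}\Q$.
\end{proof}

The vectors that represent classes in the coherent cohomology of unitary Shimura varieties lie in the minimal $K$-type. Theorem \ref{app2} therefore gives the rationality of the Archimedean Ichino--Ikeda integrals on such vectors, in every signature and for every weight.

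\end{document}
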